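\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Dk}{\mathcal D}
\newcommand{\Uk}{\mathcal U}
\newcommand{\Vk}{\mathcal V}
\newcommand{\Tk}{\mathcal T}
\newcommand{\Ck}{\mathcal C}
\newcommand{\Fk}{\mathcal F}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\lam}{\lambda}
\newcommand{\Gam}{\Gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

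\begin{document}

\title[Entropy rigidity for random surface automorphisms]{Entropy rigidity and singular Green currents for random automorphisms of complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider compositions of i.i.d.\ automorphisms of a compact K\"ahler surface which generate a non-elementary group and have a finite logarithmic moment. Cohen proved that such a system has a unique measure of maximal fiber entropy, and asked whether Kummer examples are the only ones in which it arises from a stationary measure. Theorem~\ref{th:main} shows that they are. In all other cases the random Green currents and the sample measures of maximal entropy are almost surely singular with respect to any prescribed measure, and both Ruelle inequalities are strict. No symmetry of the random walk, invariant volume form, or parabolic element is required.
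\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the ergodic theory of random automorphisms of compact complex surfaces. A single automorphism $f$ of a projective surface, of positive entropy, has two {\em Green currents} $T_f^\pm$, and their intersection $\mu_f$ is its unique measure of maximal entropy. This is due to Cantat \cite{Ca1} and extends the theory of Bedford, Lyubich, and Smillie \cite{BLS}; see also \cite{Du1} and the survey \cite{Ca2}. The simplest such maps are the {\em Kummer examples}, obtained from affine maps of complex tori by taking finite quotients and blowing up. For them $\mu_f$ is the image of Haar measure.

There is a long series of results saying that a measure of maximal entropy can be regular only in an algebraic model. Early instances are the theorems of Katok \cite{Ka2} on geodesic flows and of Zdunik \cite{Zd} on rational maps; see \cite{BD} for endomorphisms of projective spaces. Cantat and Dupont \cite{CDup} proved that $\mu_f$ is absolutely continuous only for Kummer examples, and Filip and Tosatti \cite{FT1} gave another proof for K3 surfaces, which covers the non-projective ones. Cantat and Dujardin \cite{CD2} showed that a non-elementary group {\em containing parabolic elements} is of Kummer type if all its elements of positive entropy have the same measure $\mu_f$. For coincidences between such measures in the case of polynomial automorphisms of $\C^2$, see \cite{Du2}.

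Here the automorphism is chosen at random at each step, independently, with a law $\nu$. Green currents $T^+_\om$ and $T^-_\om$, which depend respectively on the future and on the past of the itinerary $\om$, were constructed in \cite{CD1}; see \cite{FT2} for another approach on K3 surfaces. Much of the work in this setting concerns the classification of {\em stationary measures} \cite{CD1,Ro}, since they describe the random orbits of a given point. Recently Cohen \cite{Co} proved that the normalized products $m_\om$ of $T_\om^+$ and $T_\om^-$ form the unique invariant measure $m$ of maximal fiber entropy. In the Kummer case $m$ arises from a stationary measure, and Cohen asked whether the converse is true \cite[Question D.1]{Co}.

Our purpose is to answer this question affirmatively, in the full generality of \cite{Co}. Thus, outside of the Kummer case, no stationary measure has maximal entropy. We also obtain a random form of the Cantat--Dupont theorem, in which Lebesgue measure may be replaced by an arbitrary fixed measure, and in which it is enough to look at one of the two currents, or at one of the two Lyapunov exponents.

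The main new idea is to exploit the linear relations between the cohomology classes of Green currents. If $m$ arises from a stationary measure, an energy computation, combined with Zariski density, shows that the currents $T^-$ satisfy the same relations as their classes. This produces a finite-dimensional invariant space of currents. Rescaling these currents at saddle points bounds the multipliers of a suitable element of the group, to which the theorem of \cite{CDup} can then be applied. No classification of stationary measures is used.

\section{Preliminaries}

\subsection{Action on cohomology and Kummer groups}\label{sec:coh}
For the background see \cite{Ca2,CD1}. Let $X$ be a compact K\"ahler surface with a K\"ahler form $\kappa$. The intersection form $a\cdot b$ on $H^{1,1}(X,\R)$ has signature $(1,h^{1,1}-1)$. In particular, two non-zero nef isotropic classes have positive intersection unless they are proportional. We write $f_*=(f^{-1})^*$.

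An automorphism $f$ is {\em loxodromic} if the spectral radius $\theta=\theta(f)$ of $f^*$ is greater than $1$. There are then nef isotropic classes $e^\pm=e_f^\pm$ with
$$
f^*e^\pm=\theta^{\pm1}e^\pm,\qquad e^+\cdot e^-=1,
$$
and $f^*$ is an isometry of their orthogonal complement, which is negative definite.

A group $\Gam<\Aut(X)$ is {\em non-elementary} if its image in $GL(H^{1,1}(X,\R))$ contains a non-abelian free group. In this case, by \cite[Sections 2 and 3]{CD1}, the surface $X$ is projective, and there is a $\Gam$-invariant subspace $\Pi$ of the real N\'eron--Severi space, of signature $(1,r)$ with $r\ge2$, on which $\Gam$ acts strongly irreducibly. It is spanned by the classes $e_f^\pm$ of the loxodromic elements of $\Gam$. The image of $\Gam$ in $O(\Pi)$ is discrete, because $\Gam$ preserves integral cohomology and acts on the orthogonal complement of $\Pi$ in $H^2(X,\R)$ through a compact group.

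\begin{lemma}\label{lem:zar}
Let $S$ be a semigroup which generates a non-elementary group $\Gam$. Then $S$ contains a loxodromic element. If $e\in\Pi\setminus\{0\}$ is isotropic, then each of the sets $\{g^*e:g\in S\}$ and $\{g_*e:g\in S\}$ spans $\Pi$, and a quadratic form which vanishes on one of them vanishes on all isotropic vectors of $\Pi$.
\end{lemma}

\begin{proof}
The Zariski closure of a semigroup of invertible matrices is a group, so $S$ and $\Gam$ have the same Zariski closure in $O(\Pi)$. Its identity component acts irreducibly on $\Pi$, and the only connected irreducible Lie subgroup of $O(1,r)$ is $SO^0(1,r)$, see \cite{DO}. Over $\R$, a semigroup contains a proximal element if its Zariski closure does and acts irreducibly \cite[Chapter 6]{BQ}, which gives the first claim. The others hold because $SO^0(1,r)$ is transitive on each half of the isotropic cone.
\end{proof}

\begin{defi}[see \cite{CD2}]
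We say that $\Gam$ is a {\em Kummer group} if there are a complex torus $A$, a finite group $G<\Aut(A)$, and a birational morphism $\pi:X\to A/G$, such that every element of $\Gam$ descends to an automorphism of $A/G$ which is induced by an affine automorphism of $A$ normalizing $G$. In \cite{Co} the term {\em simultaneous Kummer example} is used.
\end{defi}

\subsection{Currents and energy}\label{sec:energy}
Let $\Dk$ be the real vector space spanned by the closed positive $(1,1)$-currents on $X$ with continuous local potentials. It contains the smooth closed real $(1,1)$-forms. Let $\Uk$ be the space of continuous functions $u$ with $dd^cu\in\Dk$. Every $R\in\Dk$ whose class $[R]$ is zero equals $dd^cu$ for some $u\in\Uk$.

We use the following standard facts of Bedford--Taylor theory \cite{BT,GZ}. For $R,R'\in\Dk$ the product $R\wedge R'$ is a signed measure of total mass $[R]\cdot[R']$, which does not charge proper analytic sets. It is symmetric and bilinear, and it is positive if $R$ and $R'$ are. Hence
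\begin{equation}\label{eq:iso}
R\wedge R=0\quad\mbox{if $R\ge0$ and $[R]$ is isotropic}.
\end{equation}
Say that positive currents converge {\em strongly} if they have local potentials which converge uniformly. The wedge product of positive currents is continuous under strong convergence of both factors. It is also continuous under weak convergence of one factor when the other is fixed.

For $u,v\in\Uk$ and $R\in\Dk$ one can integrate by parts:
\begin{equation}\label{eq:ibp}
\int u\,dd^cv\wedge R=\int v\,dd^cu\wedge R.
\end{equation}
Define the {\em energy}
$$
E(u;R):=-\int u\,dd^cu\wedge R=\int du\wedge d^cu\wedge R.
$$
It is quadratic in $u$ and linear in $R$, and the measure $du\wedge d^cu\wedge R$ is positive on any open set where $R\ge0$. The energy has the following properties.

\smallskip

{\bf (E1)} $E(u;dd^cv)=-\int v\,(dd^cu)^2$.

{\bf (E2)} If $dd^cu\wedge R=0$, then $E(w+u;R)=E(w;R)$ for all $w\in\Uk$.

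{\bf (E3)} If $R\ge0$ and $E(u;R)=0$, then $dd^cu\wedge R=0$.

{\bf (E4)} $E(u\circ h;R)=E(u;h_*R)$ for $h\in\Aut(X)$.

\smallskip

\noindent The first two follow from \eqref{eq:ibp}, and the last is a change of variables. For {\bf (E3)}, the Cauchy--Schwarz inequality gives $\int\varphi\,dd^cu\wedge R=0$ for every smooth $\varphi$.

Finally, let $T\in\Dk$ be positive, with $[T]\in\Pi$ nef and $[T]\cdot[T]>0$. By Kodaira's lemma, $[T]$ is the sum of an ample class and the class of an effective real divisor. Hence there are $\eps>0$ and a continuous function $\psi:X\to[-\infty,\infty)$ such that
\begin{equation}\label{eq:kod}
T+dd^c\psi\ge\eps\kappa,\quad\mbox{and $Z:=\{\psi=-\infty\}$ is a proper analytic subset}.
\end{equation}

\subsection{A single automorphism}
Let $f$ be a loxodromic automorphism of a projective surface. Each of the classes $e^\pm$ contains a unique closed positive current $T_f^\pm$. It belongs to $\Dk$, and $f^*T_f^\pm=\theta^{\pm1}T_f^\pm$; see \cite[Section 2]{CDup}. For every positive $R\in\Dk$,
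\begin{equation}\label{eq:conv}
\theta^{-n}(f^n)^*R\to([R]\cdot e^-)\,T_f^+,\qquad \theta^{-n}(f^n)_*R\to([R]\cdot e^+)\,T_f^-
\end{equation}
strongly. Indeed, $R$ is the sum of a combination of $T_f^\pm$, a current $dd^cu$ with $u\in\Uk$, and a smooth form $\eta$ whose class is orthogonal to $e^\pm$. The classes of the forms $(f^{\pm n})^*\eta$ are bounded, so by telescoping their potentials are $O(n)$.

The probability measure $\mu_f=T_f^+\wedge T_f^-$ is ergodic and has entropy $\log\theta$. It has two Lyapunov exponents $\chi^\pm(f)$, each of real multiplicity two, and Ruelle's inequality gives $\chi^+(f)\ge\frac12\log\theta$ and $\chi^-(f)\le-\frac12\log\theta$.

\begin{theorem}[{Cantat and Dupont \cite[Section 1]{CDup}}]\label{th:CDup}
Suppose that $\chi^+(f)=-\chi^-(f)=\frac12\log\theta$. Then there are a birational morphism $\pi:X\to X_0$ onto an orbifold and a finite orbifold cover $Y\to X_0$ by a complex torus, such that $f$ descends to an automorphism of $X_0$ which lifts to an automorphism of $Y$.
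\end{theorem}

\begin{theorem}[Katok \cite{Ka1}; see \cite{ACW} for this form]\label{th:katok}
An ergodic hyperbolic measure of a $C^2$ diffeomorphism of a compact manifold is a weak limit of uniform measures on hyperbolic periodic orbits whose Lyapunov exponents converge to those of the measure.
\end{theorem}

\subsection{Random automorphisms}
Let $\nu$ be a Borel probability measure on $\Aut(X)$, and let $\Gam$ be the group generated by its support. Our standing assumptions are:

\smallskip

{\bf (A1)} the group $\Gam$ is non-elementary;

{\bf (A2)} $\int\bigl(\log\|f\|_{C^1}+\log\|f^{-1}\|_{C^1}\bigr)\,d\nu(f)<\infty$.

\smallskip

\noindent Let $\Om=(\supp\nu)^\Z$, with the measure $\PP=\nu^\Z$ and the left shift $\sigma$. The {\em future} of $\om=(f_n)\in\Om$ is $(f_n)_{n\ge0}$, and its {\em past} is $(f_n)_{n<0}$. Consider the skew product
$$
F(\om,x)=(\sigma\om,f_0(x)),\qquad F^n(\om,x)=(\sigma^n\om,f^n_\om(x)),\quad n\in\Z.
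$$
The {\em trace measure} of a positive current $T$ is $T\wedge\kappa$, and the {\em mass} of $T$ is $\int T\wedge\kappa$.

\begin{theorem}[{Cantat and Dujardin \cite[Sections 5 and 6]{CD1}}]\label{th:CD}
The limit $\lam=\lim_n\frac1n\log\|(f_\om^n)^*\|_{H^{1,1}}$ is almost surely a positive constant. For a.e.\ $\om$ the forms $(f_\om^{\pm n})^*\kappa$, normalized to have mass $1$, converge weakly as $n\to+\infty$ to currents $T_\om^\pm\in\Dk$. The classes $[T^\pm_\om]$ are nef isotropic elements of $\Pi$, their laws have no atoms, and they contain no other closed positive currents.
\end{theorem}

By construction, $T^+_\om$ depends only on the future, $T^-_\om$ depends only on the past, and $f_0^*T^\pm_{\sigma\om}$ is a positive multiple of $T_\om^\pm$. By independence, $[T^+_\om]\cdot[T^-_\om]>0$ almost surely. Put
$$
m_\om=\frac{T^+_\om\wedge T^-_\om}{[T^+_\om]\cdot[T^-_\om]},\qquad m=\int\delta_\om\times m_\om\,d\PP(\om).
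$$

\begin{theorem}[{Cohen \cite[Section 1]{Co}}]\label{th:cohen}
Among the $F$-invariant probability measures which project to $\PP$, the measure $m$ is the only one of maximal fiber entropy, and its fiber entropy equals $\lam$.
\end{theorem}

Here the fiber entropy is the entropy of $F$ relative to the factor $(\Om,\sigma,\PP)$. Uniqueness and the ergodic decomposition show that $m$ is ergodic. By Ruelle's inequality, its two Lyapunov exponents satisfy $\chi^+\ge\frac12\lam$ and $\chi^-\le-\frac12\lam$.

A probability measure $\mu$ on $X$ is {\em stationary} if $\int f_*\mu\,d\nu(f)=\mu$. There is then a unique $F$-invariant measure whose projection to the pairs (future, point) is $\nu^\N\times\mu$. We say that this measure {\em arises from} $\mu$, and its fiber entropy is, by definition, that of $\mu$.

\subsection{A transitivity result}\label{sec:frames}
Let $\Lambda$ be the limit set of $\Gam$ in the boundary of the hyperbolic space $\{a\in\Pi:\ a\cdot a=1,\ a\cdot[\kappa]>0\}$. We view $\Lambda$ as a union of nef isotropic rays. Every $\Gam$-orbit of rays in $\Lambda$ is dense, and the pairs of rays spanned by $(e_g^+,e_g^-)$, with $g\in\Gam$ loxodromic, are dense in $\Lambda\times\Lambda$, see \cite{Eb}.

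Let $\Fk$ be the set of positively oriented orthonormal bases $(a_0,\ldots,a_r)$ of $\Pi$ with $a_0\cdot a_0=1$ and $a_0\pm a_1\in\Lambda$. The {\em frame flow} multiplies $a_0\pm a_1$ by $\exp(\pm t)$ and fixes $a_2,\ldots,a_r$. The image of $\Gam$ in $O(\Pi)$ has a torsion-free subgroup $\Gam_0<SO^0(\Pi)$ of finite index. Since $\Gam_0$ is discrete and Zariski dense, the following theorem applies to it.

\begin{theorem}[{\cite{MS}; see also \cite{GR}}]\label{th:frame}
The frame flow on $\Gam_0\backslash\Fk$ has a dense orbit.
\end{theorem}

\section{The main result: rigidity and singularity}

\begin{theorem}\label{th:main}
Let $X$ be a compact K\"ahler surface, and let $\nu$ be a probability measure on $\Aut(X)$ satisfying {\bf (A1)} and {\bf (A2)}. The following are equivalent.
\begin{enumerate}
\item[{\bf (i)}] $\Gam$ is a Kummer group.
\item[{\bf (ii)}] The measure $m$ arises from a stationary measure.
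\item[{\bf (iii)}] Some stationary measure has fiber entropy $\lam$.
\item[{\bf (iv)}] There is a finite Borel measure $\rho$ on $X$ such that, with positive probability, $m_\om$ is not singular with respect to $\rho$.
\item[{\bf (v)}] There is a finite Borel measure $\rho$ on $X$ such that, with positive probability, $T^+_\om\wedge\kappa$ is not singular with respect to $\rho$.
\item[{\bf (vi)}] $\chi^+=\frac12\lam$.
\end{enumerate}
The same is true with $T^-_\om$ in {\bf (v)} and with $-\chi^-$ in {\bf (vi)}.
\end{theorem}

The central claim is (ii) $\Rightarrow$ (i), which answers Cohen's question. It rests on the following deterministic statement, proved after the theorem.

\begin{prop}\label{prop:rigid}
Let $S\subset\Aut(X)$ be a semigroup which contains the identity and generates a non-elementary group $\Gam$, and let $f\in S$ be loxodromic. Suppose that for each $h\in S$ the measures
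$$
g^*T_f^+\wedge h_*T_f^-,\qquad g\in S,
$$
are multiples of one probability measure, which may depend on $h$. Then $\Gam$ is a Kummer group.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The equivalence of (ii) and (iii) is contained in Theorem~\ref{th:cohen}. The last sentence of the theorem follows from the rest by replacing $\nu$ with its image under $f\mapsto f^{-1}$.

\smallskip

{\em (i) implies the other conditions.} The affine lifts of the elements of $\Gam$ form a group which is not virtually solvable, and a subgroup of finite index centralizes $G$. Hence the linear parts of the elements of $G$ are scalars. So every constant real $(1,1)$-form on $A$ descends to $A/G$ with continuous local potentials, and pulls back to an element of $\Dk$. These currents are smooth outside a proper analytic set, which they do not charge, and thus they are absolutely continuous.

Their classes form a $\Gam$-invariant space of signature $(1,3)$. This space contains $\Pi$, since its orthogonal complement is negative definite. Its isotropic classes of positive mass come from semipositive forms. By the uniqueness in Theorem~\ref{th:CD}, both $T^\pm_\om$ come from constant forms, and $m_\om$ is the image of Haar measure. This gives (ii), (iv), and (v). By recurrence, $\chi^+$ may be computed in the flat metric. A matrix $M$ acts on Hermitian forms with norm $\|M\|^2$, so $\lam=2\chi^+$.

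\smallskip

{\em Each of (iv), (v), (vi) implies (ii).} Consider the probability measure
$$
\tau=\int\delta_\om\times(T_\om^+\wedge\kappa)\,d\PP(\om).
$$
Part (a) of the next lemma is a form of Breiman's law of large numbers \cite{Br}; compare \cite[Proposition 5.1]{SW}. Passing by Fubini's theorem from such a pointwise statement to singularity with respect to an arbitrary measure is an argument used in \cite{So} for spectral measures of random $S$-adic systems.

\begin{lemma}\label{lem:breiman}
If {\rm (ii)} fails, there are a number $c\ne0$ and a bounded function $\Psi$ on $\Om\times X$ whose averages $A_N=\frac1N\sum_{n=0}^{N-1}\Psi\circ F^n$ satisfy:

{\rm (a)} for every $x\in X$, we have $A_N(\om,x)\to0$ for a.e.\ $\om$;

{\rm (b)} $A_N\to c$, both $m$-almost everywhere and in $L^1(\tau)$;

{\rm (c)} $A_N(\om,x)-A_N(\om,y)\to0$ whenever ${\rm dist}(f_\om^n(x),f_\om^n(y))\to0$.
\end{lemma}

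\begin{proof}[Proof of the lemma]
Since (ii) fails, the future and the point are not independent under $m$. Hence there are $\varphi\in C(X)$ and a bounded function $\zeta$ of $(f_0,\ldots,f_{k-1})$, of mean zero, such that $\Psi(\om,x)=\zeta(\om)\varphi(x)$ has integral $c\ne0$ with respect to $m$. Property (c) is clear.

For fixed $x$, the bounded random variables $\zeta(\sigma^n\om)\varphi(f^n_\om(x))$ are orthogonal when their indices differ by at least $k$. Thus $\int A_N(\om,x)^2\,d\PP=O(1/N)$. This gives (a) along the squares, and then along all $N$ because $\Psi$ is bounded.

The first part of (b) is the ergodic theorem. The fiber of $F^n_*\tau$ over $\om$ is the probability measure proportional to $T_\om^+\wedge(f_\om^{-n})^*\kappa$. By Theorem~\ref{th:CD} it converges weakly to $m_\om$ for a.e.\ $\om$. For fixed $K$, the function $|A_K-c|$ is bounded and continuous in $x$, and $A_N=\frac1N\sum_{n<N}A_K\circ F^n+O(K/N)$. Therefore,
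$$
\limsup_{N\to\infty}\int|A_N-c|\,d\tau\le\lim_{n\to\infty}\int|A_K-c|\,dF^n_*\tau=\int|A_K-c|\,dm.
$$
The right-hand side tends to $0$ as $K\to\infty$.
\end{proof}

Suppose that (ii) fails, and let $B_\om=\{x:\ A_N(\om,x)\to0\}$. For any finite measure $\rho$, part (a) and Fubini's theorem give
\begin{equation}\label{eq:fub}
\rho(X\setminus B_\om)=0\quad\mbox{for a.e.\ }\om.
\end{equation}
By (b), the set $B_\om$ is almost surely null both for $m_\om$ and for $T_\om^+\wedge\kappa$. So (iv) and (v) fail.

Assume that (vi) holds nevertheless. Then the fiber entropy of $m$ is the sum of its positive exponents, counted with multiplicity. By the theorem of Bahnm\"uller and Liu \cite{BL}, this implies that the measures $m_\om$ have absolutely continuous conditional measures on unstable manifolds. (The required integrability of the logarithms of the $C^2$ norms follows from {\bf (A2)} and the Cauchy estimates.) So for a.e.\ $\om$ some local unstable disk $W$ contains a compact set $K$ of positive area on which $A_N(\om,\cdot)\to c$.

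By Lusin's theorem, we may assume that the points of $K$ have local stable disks which are transverse to $W$ and vary continuously. After shrinking $K$, there are coordinates $(z,w)$ in which $W=\{w=0\}$ and these disks are disjoint holomorphic graphs $z=h_w(a)$, $a\in K$. This is a holomorphic motion, so each $h_w$ extends to a quasiconformal map \cite{Sl}, and $h_w(K)$ has positive area. The union of the disks thus has positive volume, and by (c) it is disjoint from $B_\om$. This contradicts \eqref{eq:fub} for $\rho=\kappa^2$.

\smallskip

{\em (ii) implies (i).} Let $m$ arise from $\mu$. By invariance, the conditional expectation of $m_\om$ given $(f_k)_{k\ge-n}$ is $(f_{-1}\circ\cdots\circ f_{-n})_*\mu$. By martingale convergence, $m_\om$ is almost surely a function of the past alone.

Let $S$ be the semigroup generated by $\supp\nu$ and the identity, and fix a loxodromic $f\in S$. Write $P=T_\om^+$ and $Q=T_\om^-$. Insert $k$ independent $\nu$-distributed maps at the beginning of the future, and $\ell$ such maps at the end of the past. Up to positive factors this replaces $P$ by $g^*P$ and $Q$ by $h_*Q$, where $g$ and $h$ are the two compositions. Neither insertion changes the law of the itinerary, so almost surely
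\begin{equation}\label{eq:prop}
([P]\cdot[h_*Q])\;g^*P\wedge h_*Q=([g^*P]\cdot[h_*Q])\;P\wedge h_*Q.
\end{equation}
Both sides are continuous in $(g,h)$. Hence, for a.e.\ $\om$, the identity \eqref{eq:prop} holds for all $g,h\in S$.

The image of $\Gam$ in $O(\Pi)$ is countable, and the laws of the independent classes $[P]$ and $[Q]$ have no atoms. So we can choose such an $\om$ for which the numbers $[P]\cdot e_f^-$, $[Q]\cdot e_f^+$, and $[P]\cdot[h_*Q]$, $h\in S$, are all positive. Fix $h\in S$. By \eqref{eq:prop}, for each $n$ the measures
$$
g^*\bigl(\theta^{-n}(f^n)^*P\bigr)\wedge h_*\bigl(\theta^{-n}(f^n)_*Q\bigr),\qquad g\in S,
$$
are multiples of one probability measure. Take a subsequence along which these probability measures converge. In view of \eqref{eq:conv}, we obtain the hypothesis of Proposition~\ref{prop:rigid}, and (i) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
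Let $\Vk^+\subset\Dk$ be the linear span of the currents $g^*T_f^+$, $g\in S$. Let $\Tk$ be the set of positive multiples of the currents $h_*T_f^-$, $h\in S$, and let $\Vk^-$ be its linear span. Then $h^*\Vk^+\subset\Vk^+$ and $h_*\Vk^-\subset\Vk^-$ for $h\in S$. By Lemma~\ref{lem:zar}, the map $R\mapsto[R]$ sends each of $\Vk^\pm$ onto $\Pi$. By hypothesis and linearity, for each $T\in\Tk$ there is a probability measure $\mu_T$ such that
\begin{equation}\label{eq:H}
R\wedge T=([R]\cdot[T])\,\mu_T\quad\mbox{for all }R\in\Vk^+.
\end{equation}
In particular,
\begin{equation}\label{eq:H0}
dd^cu\wedge T=0\quad\mbox{whenever $dd^cu\in\Vk^+$ and $T\in\Vk^-$}.
\end{equation}

\smallskip

{\sc Step 1.} {\em If $dd^cu\in\Vk^+$ and $dd^cv\in\Vk^-$, then}
\begin{equation}\label{eq:step1}
\int u\,dd^cv\wedge R=0\quad\mbox{\em for all }R\in\Dk.
\end{equation}

Let $T=h_*T_f^-$. By \eqref{eq:ibp} and \eqref{eq:H0}, the functional $R\mapsto\int u\,R\wedge T$ on $\Dk$ vanishes on exact currents. So it equals $\gamma\cdot[R]$ for some $\gamma\in H^{1,1}(X,\R)$. Apply it to $R=(h\circ f^n)_*\eta$, where $\eta$ is a K\"ahler form. Since $R\wedge T$ is a positive measure,
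$$
\bigl|(f^n)^*h^*\gamma\cdot[\eta]\bigr|\le\|u\|_\infty\,[R]\cdot[T]=\|u\|_\infty\,\theta^{-n}\,e_f^-\cdot[\eta].
$$
K\"ahler classes span $H^{1,1}(X,\R)$, so $(f^n)^*h^*\gamma\to0$, and $h^*\gamma$ is a multiple of $e_f^-$. Thus for each $T\in\Tk$ there is a constant $c_T$ with
$$
\int u\,R\wedge T=c_T\,[R]\cdot[T],\qquad R\in\Dk.
$$
Taking $R=T'\in\Tk$ and exchanging $T$ and $T'$, we see that $c_T=c_{T'}$ if $[T]$ and $[T']$ are not proportional. If they are, we compare both currents with a third one. So $c_T$ does not depend on $T$, and the last formula extends linearly to all $T\in\Vk^-$. For $T=dd^cv$ it becomes \eqref{eq:step1}.

\smallskip

{\sc Step 2.} {\em If $dd^cv\in\Vk^-$, and $R\in\Vk^+$ has an isotropic class, then}
\begin{equation}\label{eq:step2}
\int v\,R\wedge R=0.
\end{equation}

Consider the quadratic form $q(R)=\int v\,R\wedge R$ on $\Vk^+$. For $dd^cu\in\Vk^+$, by \eqref{eq:ibp} and \eqref{eq:step1},
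$$
q(R+dd^cu)-q(R)=\int u\,dd^cv\wedge(2R+dd^cu)=0.
$$
So $q$ descends to a quadratic form on $\Pi$. By \eqref{eq:iso} it vanishes at $g^*e_f^+$ for all $g\in S$. By Lemma~\ref{lem:zar} it vanishes at every isotropic vector.

\smallskip

{\sc Step 3.} {\em There is a probability measure $\mu$ such that}
\begin{equation}\label{eq:step3}
T\wedge T'=([T]\cdot[T'])\,\mu\quad\mbox{\em for all }T,T'\in\Vk^-.
\end{equation}

Given $T\in\Tk$, choose $R\in\Vk^+$ with $[R]=[T]$, and write $R-T=dd^cw$. (The current $R$ need not be positive.) Define
$$
b_T(T')=E(w;T'),\qquad T'\in\Vk^-.
$$
By \eqref{eq:H0} and {\bf (E2)}, this does not depend on the choice of $R$ and $w$. We have $R\wedge T=0$ by \eqref{eq:H} and $T\wedge T=0$ by \eqref{eq:iso}, so $(dd^cw)^2=R\wedge R$. Hence, for $dd^cv\in\Vk^-$, property {\bf (E1)} and \eqref{eq:step2} give
$$
b_T(dd^cv)=-\int v\,R\wedge R=0.
$$
Therefore $b_T$ descends to a linear form on $\Pi$.

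Suppose that $h\in S$ and that $h^*T$ also belongs to $\Tk$. Then $h^*R$ and $w\circ h$ are admissible choices for $h^*T$, so {\bf (E4)} yields
\begin{equation}\label{eq:equiv}
b_T\circ h_*=b_{h^*T}.
\end{equation}
Moreover, $b_{tT}=t^2b_T$ for $t>0$. For $T=T_f^-$ and $h=f$ we get $b_T\circ f_*=\theta^{-2}b_T$. But all eigenvalues of $f_*$ have modulus at least $\theta^{-1}$, so $b_{T_f^-}=0$. Applying \eqref{eq:equiv} to $T=h_*T_f^-$, we conclude that $b_T=0$ for every $T\in\Tk$.

Now let $T,T'\in\Tk$. Since $T'\ge0$ and $E(w;T')=0$, property {\bf (E3)} gives $dd^cw\wedge T'=0$, that is,
$$
T\wedge T'=R\wedge T'=([T]\cdot[T'])\,\mu_{T'}.
$$
The left-hand side is symmetric, so $\mu_T=\mu_{T'}$ when the classes are not proportional. As in Step 1, all the $\mu_T$ coincide, and \eqref{eq:step3} follows by bilinearity.

\smallskip

{\sc Step 4.} {\em The map $T\mapsto[T]$ is injective on $\Vk^-$.}

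This is the usual uniqueness argument for the Monge--Amp\`ere equation; compare \cite{Bl}. Let $dd^cv\in\Vk^-$. By \eqref{eq:step3}, we have $(dd^cv)^2=0$ and $dd^cv\wedge T=0$ for all $T\in\Vk^-$. Together with {\bf (E1)}, this shows that
$$
E(v;T+dd^c\varphi)=0\quad\mbox{for all }T\in\Vk^-,\ \varphi\in\Uk.
$$
Let $T$ be the sum of two elements of $\Tk$ with non-proportional classes, take $\psi$ from \eqref{eq:kod}, and put $\varphi=\max(\psi,-M)$. The current $T+dd^c\varphi$ is positive, has continuous potentials, and dominates $\eps\kappa$ on the open set $\{\psi>-M\}$. Hence $dv=0$ on this set. Letting $M\to\infty$, we find that $v$ is constant on the connected dense set $X\setminus Z$, and so on $X$.

Thus $\Vk^-$ is finite-dimensional. Each $h_*$, $h\in S$, maps it injectively into itself, hence onto itself, and so $\Vk^-$ is $\Gam$-invariant. The inverse $L:\Pi\to\Vk^-$ of the class map is linear and satisfies
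\begin{equation}\label{eq:L}
g^*L(a)=L(g^*a),\qquad L(a)\wedge L(a')=(a\cdot a')\,\mu
\end{equation}
for all $g\in\Gam$ and $a,a'\in\Pi$.

\smallskip

{\sc Step 5.} {\em Some loxodromic element of $\Gam$ is a Kummer example.}

Let $\Ck\subset\Pi$ be the closed convex cone generated by $\Lambda$. Its elements are nef. The set $\{a:\ L(a)\ge0\}$ is a closed convex $\Gam$-invariant cone containing $e_f^-$, so it contains $\Ck$. We need two claims, which are proved in Section~\ref{sec:details}.

\medskip

{\sc Claim 1.} {\em There is a loxodromic $g\in\Gam$ such that $e_g^++e_g^-$ lies in the interior of $\Ck$ in $\Pi$.}

\medskip

{\sc Claim 2.} {\em For this $g$ there is a proper analytic set $Z\subset X$ with the following property. If $p\notin Z$ is a saddle point of period $k$, with multipliers $|\alpha|>1>|\beta|$, then $|\alpha|^2\le\theta(g)^k$ and $|\beta|^{-2}\le\theta(g)^k$.}

\medskip

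Since $Z$ is closed and $\mu_g(Z)=0$, the periodic orbits which approximate $\mu_g$ in Theorem~\ref{th:katok} eventually have points outside $Z$. By Claim 2 we get $|\chi^\pm(g)|\le\frac12\log\theta(g)$, and Ruelle's inequality gives equality. So Theorem~\ref{th:CDup} applies to $g$.

\smallskip

{\sc Step 6.} {\em $\Gam$ is a Kummer group.}

For a similar passage from one element to the group, see \cite{CD2}. Let $\pi:X\to X_0$ and $Y\to X_0$ be given by Theorem~\ref{th:CDup}. By the Hodge index theorem, there are only finitely many irreducible curves orthogonal to $e_g^++e_g^-$, they have negative self-intersection, and they are exactly the $g$-periodic curves. The same holds for the lift of $g$ to $Y$, which is loxodromic. A torus has no curves of negative self-intersection, so this lift has no periodic curves. It follows that $\pi$ contracts exactly the curves orthogonal to $e_g^++e_g^-$. It also follows that $Y\to X_0$ has no ramification curve, so it is unramified over the smooth locus $X_0^{\rm reg}$.

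Intersection with a curve is a non-negative functional on $\Ck$. By Claim 1, it vanishes at $e_g^++e_g^-$ if and only if it vanishes on $\Pi$. Hence the set of contracted curves is $\Gam$-invariant, and $\Gam$ acts by automorphisms on the normal surface $X_0$.

The universal cover of $X_0^{\rm reg}$ is the complement of a discrete set in the universal cover $\C^2$ of $Y$. Its deck group $\widetilde G$ contains the lattice of $Y$ with finite index. By Hartogs' theorem, any lift of an element of $\Gam$ extends to an automorphism of $\C^2$ which normalizes $\widetilde G$. Such an automorphism conjugates a sublattice of finite index into the lattice. Its derivative is therefore periodic, hence constant. So all the lifts, including the elements of $\widetilde G$, are affine, and they normalize the group $\Delta$ of translations in $\widetilde G$. It remains to take $A=\C^2/\Delta$ and $G=\widetilde G/\Delta$.
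\end{proof}

\begin{corollary}\label{cor}
Assume {\bf (A1)} and {\bf (A2)}, and suppose that $\Gam$ is not a Kummer group. Then the following hold.

{\rm (a)} The measures $m_\om$ and $T_\om^\pm\wedge\kappa$ are almost surely singular with respect to Lebesgue measure. For $\PP\times\PP$-a.e.\ $(\om,\om')$, each of them is singular with respect to $m_{\om'}$ and to $T^\pm_{\om'}\wedge\kappa$.

{\rm (b)} Every stationary measure has fiber entropy less than $\lam$, and the exponents of $m$ satisfy $\chi^+>\frac12\lam$ and $\chi^-<-\frac12\lam$.

{\rm (c)} If $\Gam$ preserves a smooth volume form, then the mean value of the top Lyapunov exponent with respect to this volume is less than $\frac12\lam$.
\end{corollary}

\begin{proof}
For (a), fix $\om'$ and apply Theorem~\ref{th:main} with $\rho=\kappa^2+m_{\om'}+(T^+_{\om'}+T^-_{\om'})\wedge\kappa$. Part (b) is contained in the theorem. An invariant volume is stationary, and by Pesin's formula \cite[Chapter IV]{LQ} its fiber entropy is twice its mean top exponent. So (c) follows from (b).
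\end{proof}

\section{Examples}

It is usually easy to see that a group is not Kummer. The first part of the proof of Theorem~\ref{th:main} shows that $\dim\Pi\le4$ for a Kummer group. Moreover, by the classification recalled in \cite[Section 1.3]{CDup}, there are no Kummer examples of positive entropy on Enriques surfaces, nor on K3 surfaces of Picard number less than $17$.

\begin{example}
Let $X$ be a very general surface of degree $(2,2,2)$ in a product of three projective lines. It is a K3 surface of Picard number $3$. The three projections which forget a coordinate are double covers, and their involutions generate a non-elementary group \cite[Section 3]{CD1}. All the conclusions of Corollary~\ref{cor} hold when these involutions are chosen with any positive probabilities. They also hold for every $\nu$ satisfying {\bf (A1)} and {\bf (A2)} on an Enriques surface.
\end{example}

\begin{example}
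Let $X$ be a general Coble surface, that is, the blow-up of the plane at the ten nodes of a general rational sextic. Its automorphism group acts on a subspace of signature $(1,9)$ as a lattice, see \cite{CDo}. Hence parts (a) and (b) of Corollary~\ref{cor} hold for any $\nu$ which satisfies {\bf (A2)} and whose support generates a subgroup of finite index in $\Aut(X)$.
\end{example}

\begin{remark}
Assumption {\bf (A1)} cannot be replaced by $\lam>0$. If $\nu$ is the point mass at any loxodromic automorphism $f$, then $m_\om=\mu_f$ is stationary.
\end{remark}

\section{Proofs of the two claims}\label{sec:details}

\begin{proof}[Proof of Claim 1]
Let $(a_0,\ldots,a_r)\in\Fk$ have a dense orbit, as in Theorem~\ref{th:frame}. Clearly $a_0\in\Ck$. Suppose that $a_0$ is not an interior point. Then there is $b\in\Pi\setminus\{0\}$ which pairs non-negatively with $\Ck$ and satisfies $b\cdot a_0=0$. Since $a_0\pm a_1\in\Ck$, also $b\cdot a_1=0$, and so $b=\sum_{i\ge2}t_ia_i$.

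Consider the frames $(a_i')\in\Fk$ for which $\sum_{i\ge2}t_ia_i'$ pairs non-negatively with $\Ck$. They form a closed set, invariant under $\Gam_0$ and the frame flow, which contains our frame. So this set is all of $\Fk$. In particular, it contains the frame $(a_0,(-1)^{r-1}a_1,-a_2,\ldots,-a_r)$, for which the sum equals $-b$. Thus $b$ is orthogonal to $\Ck$, which is impossible because $\Ck$ spans $\Pi$.

So $a_0$ is an interior point. Approximate the rays of $a_0\pm a_1$ by those of $e_g^\pm$. Then some positive combination of $e_g^+$ and $e_g^-$ is interior to $\Ck$, and by convexity so is every positive combination.
\end{proof}

\begin{proof}[Proof of Claim 2]
We use a rescaling argument, as is customary for Latt\`es and Kummer rigidity \cite{BD,CDup}. Here it is applied to a third, signed current, which is supplied by $L$.

Write $e^\pm=e_g^\pm$ and $\theta=\theta(g)$. The positive currents $T^\pm=L(e^\pm)$ are the Green currents of $g$. Since $\dim\Pi\ge3$, the sphere
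$$
\Sigma=\{e\in\Pi:\ e\cdot e^\pm=0,\ e\cdot e=-1\}
$$
is non-empty. It is compact and $g^*$-invariant. By Claim 1, there is $C_0$ with $C_0(e^++e^-)+\Sigma\subset\Ck$. Applying $(g^n)^*$, we get $C_0(\theta^ne^++\theta^{-n}e^-)+\Sigma\subset\Ck$ for all $n\in\Z$. Fix $e\in\Sigma$, and put $N=L(e)$ and $C=C_0\theta$. In view of \eqref{eq:L},
\begin{equation}\label{eq:dom}
N\wedge N=-T^+\wedge T^-,\qquad \pm N\le C(sT^++s^{-1}T^-)\quad\mbox{for all }s>0.
\end{equation}
Let $\psi$ and $Z$ be given by \eqref{eq:kod} for $T^++T^-$, and let $p\notin Z$ be a saddle point. Replacing $g$ by an iterate, which does not affect \eqref{eq:dom}, we may assume that $g(p)=p$.

\smallskip

{\em The slices.} Parametrize the unstable and stable manifolds of $p$ by injective holomorphic immersions $\xi^u,\xi^s:\C\to X$ which send $0$ to $p$ and satisfy $g(\xi^u(z))=\xi^u(\alpha z)$ and $g(\xi^s(w))=\xi^s(\beta w)$. Let $D_t\subset\C$ be the disk of radius $t$ centered at $0$. The measures $\rho^u=(\xi^u)^*T^+$ and $\rho^s=(\xi^s)^*T^-$ satisfy
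\begin{equation}\label{eq:scal}
\rho^u(D_{|\alpha|t})=\theta\,\rho^u(D_t),\qquad\rho^s(D_{t/|\beta|})=\theta\,\rho^s(D_t).
\end{equation}
Both are non-zero. Indeed, the measure $(\xi^u)^*T^-$ is zero, because its mass on $D_{|\alpha|t}$ is $\theta^{-1}$ times its mass on the smaller disk $D_t$. If $\rho^u$ were zero too, then $dd^c(\psi\circ\xi^u)\ge\eps(\xi^u)^*\kappa$. Thus $\psi\circ\xi^u$, which is finite at $0$, would be a non-constant subharmonic function on $\C$ that is bounded above. This is impossible. The argument for $\rho^s$ is the same.

\smallskip

{\em The rescaling.} Choose a local parametrization $\Phi$ of $X$ near $p$ with $\Phi(z,0)=\xi^u(z)$ and $\Phi(0,w)=\xi^s(w)$. Put $\Phi_n(z,w)=\Phi(\alpha^{-n}z,\beta^nw)$. Then, locally uniformly on $\C^2$,
\begin{equation}\label{eq:resc}
g^n\circ\Phi_n(z,w)\to\xi^u(z),\qquad g^{-n}\circ\Phi_n(z,w)\to\xi^s(w).
\end{equation}
To see this, note that in our coordinates
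$$
g(z,w)=\bigl(\alpha z\,(1+O(|w|)),\ \beta w\,(1+O(|z|))\bigr).
$$
On a small bidisk the second coordinate is contracted by a factor $\delta<1$. If $z$ is small, $w$ is bounded, and $n$ is large, induction shows that the iterates $(z_j,w_j)$ of $(\alpha^{-n}z,\beta^nw)$ stay in the bidisk for $j\le n$, with
$$
|w_j|\le\delta^j|\beta^nw|,\qquad z_j=\alpha^{j-n}z\,\bigl(1+O(|\beta|^n)\bigr).
$$
This proves the first limit for small $z$. The general case follows from $\Phi_n(z,w)=\Phi_{n-j}(\alpha^{-j}z,\beta^jw)$ with $j$ fixed. The second limit is symmetric.

Define $T_n^\pm=\theta^n\Phi_n^*T^\pm$ and $N_n=\theta^n\Phi_n^*N$. These currents again satisfy \eqref{eq:dom}. Since $T_n^\pm=(g^{\pm n}\circ\Phi_n)^*T^\pm$, we see from \eqref{eq:resc} that
$$
T_n^+\to U:={\rm pr}_1^*\rho^u,\qquad T_n^-\to V:={\rm pr}_2^*\rho^s
$$
strongly, where ${\rm pr}_1$ and ${\rm pr}_2$ are the coordinate projections. Consequently,
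\begin{equation}\label{eq:NN}
N_n\wedge N_n\to-U\wedge V=-\rho^u\times\rho^s\ne0.
\end{equation}
The currents $N_n$ have locally bounded mass. Passing to a subsequence, we may assume that they converge weakly to a closed real $(1,1)$-current $N_\infty$ on $\C^2$, with
\begin{equation}\label{eq:dom2}
\pm N_\infty\le C(sU+s^{-1}V)\quad\mbox{for all }s>0.
\end{equation}

\smallskip

{\em The limit is not zero.} Suppose that $N_\infty=0$. On a small ball, let $u_n$ be potentials of $C(T_n^++T_n^-)$ which converge uniformly to a continuous function $u$. The positive currents $dd^cu_n+N_n$ converge weakly to $dd^cu$. So on a smaller ball they have plurisubharmonic potentials $v_n$, necessarily continuous, which converge to $u$ in $L^1_{\rm loc}$. The functions $2u_n-v_n$ are potentials of the positive currents $dd^cu_n-N_n$, and they too converge to $u$ in $L^1_{\rm loc}$. By Hartogs' lemma, on each compact set $K$,
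$$
\limsup_n\,\max_K\,(v_n-u)\le0,\qquad\limsup_n\,\max_K\,(2u_n-v_n-u)\le0.
$$
Hence $v_n\to u$ locally uniformly, and $N_n\wedge N_n=(dd^cv_n-dd^cu_n)^2\to0$. This holds near every point of $\C^2$, contradicting \eqref{eq:NN}.

\smallskip

{\em Conclusion.} The current $U$ has only a $dz\wedge d\bar z$ component, and $V$ has only a $dw\wedge d\bar w$ component. Letting $s\to0$ and $s\to\infty$ in \eqref{eq:dom2}, we find that both diagonal coefficients of $N_\infty$ vanish. Thus
$$
N_\infty=i\,H\,dz\wedge d\bar w+i\,\overline H\,dw\wedge d\bar z,\qquad H\ne0.
$$
Since $N_\infty$ is closed, $\partial H/\partial\bar z=\partial H/\partial w=0$ as distributions. So $H$ is an entire function of $(z,\bar w)$. In particular, $|H|$ is subharmonic in $z$, and for $t\ge1$ its integral over $D_t\times D_1$ is at least $t^2\int_{D_1\times D_1}|H|>0$.

On the other hand, positivity of $C(U+V)+N_\infty$ and the Cauchy--Schwarz inequality bound the square of this integral by a constant times the product of the masses of $U$ and $V$ on $D_t\times D_1$. Hence, with positive constants $c_1,c_2$ independent of $t\ge1$,
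$$
c_1t^4\le\Bigl(\int_{D_t\times D_1}|H|\Bigr)^2\le c_2\,\rho^u(D_t)\cdot t^2\rho^s(D_1).
$$
So $\rho^u(D_t)$ grows at least as fast as $t^2$. Taking $t=|\alpha|^n$ and using \eqref{eq:scal}, we obtain $\theta\ge|\alpha|^2$. The same argument on $D_1\times D_t$ gives $\theta\ge|\beta|^{-2}$.
\end{proof}

\end{document}
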